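\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\mathrm{Vol}_h}
\newcommand{\dist}{\mathbf{d}_h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\title{Exact deviation rates for real zeros of random sections\\ over real Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the exponential rate of the probability that a random real section of $\mathcal L^d$ has $c(d)\sqrt d$ more real zeros than expected. Here $\mathcal L$ is any real line bundle with a smooth positive metric over any real Riemann surface. There are four regimes, from Gaussian deviations to sections with only real zeros. For $n\gg\sqrt d$, the probability of having at least $n$ real zeros is $\exp(-d^2J(n/d)+O(n\log(n/\sqrt d)))$, where $J$ is a minimal energy which we compute for Kostlan polynomials. We also prove a concentration inequality of optimal order, uniform over all measurable subsets of the real locus. The main tools are a dual variational problem and $L^2$ interpolation.
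\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed connected Riemann surface with a real structure $c_\Sigma$ and non-empty real locus $\R\Sigma$. Let $(\mathcal L,h)$ be a real line bundle of degree $\ell$, with a smooth real Hermitian metric of positive curvature $\omega$, where $\int\omega=\ell$. Lengths are measured in the K\"ahler metric with area form $\omega$. The $L^2$ product defines a Gaussian measure $\mu$ on $\R H^0(\Sigma;\mathcal L^d)$. We denote by $Z_s$ the set of real zeros of $s$ and put, for measurable $A\subset\R\Sigma$,
$$N_A=\#(Z_s\cap A),\qquad \bar N_A=N_A-\E[N_A].$$
The mean of $N_A$ is equivalent to $\Vol(A)\sqrt{d/\pi}$, see \cite{gw2}. The variance of $\#Z_s$ is equivalent to $M\Vol(\R\Sigma)\sqrt d$ for a universal constant $M>0$, see \cite{lp,anc}.
\begin{center}\emph{How unlikely is a given deviation from the mean?}\end{center}

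Ancona \cite[Theorem 1.1]{anc} bounded $\mu\{|\bar N_A|>c\sqrt d\}$, for any $c=c(d)$ and any $k$, by $O(c^{-k}d^{-1/2}\log d)$. For $A=\R\Sigma$ he obtained $O(c^{-k}d^{-(1+\alpha)/2})$ with any $\alpha<1$, and he suggested that an exponential bound holds for real analytic metrics. The moment asymptotics of Ancona and Letendre \cite{al} improve the second bound to $O((c^2\sqrt d)^{-k})$, see also \cite{gass,agls}. For large $c$, Gayet and Welschinger \cite[Theorem 2]{gw} proved the bound $Cd^{3/2}e^{-\kappa c^2}$. For the roots of Kostlan polynomials in a large interval and $d^{-\kappa}\le c\le1$, Aguirre, Nguyen and Wang \cite{anw} obtained $\exp(-c^{D}\sqrt d/\log^{D'}d)$ and asked for the optimal power of $c$. Exponential concentration for stationary processes is due to Basu, Dembo, Feldheim and Zeitouni \cite{bdfz}. We prove the following.

\begin{thm}\label{conc}
There is $\kappa>0$ such that, for all large $d$, all measurable $A\subset\R\Sigma$ and all $c>0$,
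$$\mu\big\{|\bar N_A|>c\sqrt d\big\}\le2\exp\big(-\kappa(c^2+c^3)\sqrt d\big).$$
\end{thm}

This exponent has the optimal order, and the next theorem gives the exact constants. We call $A$ \emph{elementary} if it is a non-empty finite union of closed arcs of positive length. For instance, $\R\Sigma$ is elementary.

\begin{thm}\label{law}
There is a universal convex function $I:\R\to[0,\infty]$, finite on $[-1/\sqrt\pi,\infty)$ and vanishing only at $0$, with the following property. Let $A\subset\R\Sigma$ be measurable with $V=\Vol(A)>0$, and let $p_d=\mu\{\bar N_A>c(d)\sqrt d\}$.
\begin{enumerate}
\item If $d^{-1/4}\ll c(d)\ll1$, then $-\log p_d\sim\dfrac{c(d)^2\sqrt d}{2MV}$.
\item If $c(d)\to c\in(0,\infty)$, then $-\log p_d\sim VI(c/V)\sqrt d$.
\item If $1\ll c(d)\ll\sqrt d$ and $\Vol(\partial A)=0$, then $-\log p_d\sim\dfrac{\pi c(d)^3\sqrt d}{6V^2}$.
\item If $c(d)/\sqrt d\to t\in(0,\ell)$ and $A$ is elementary, then $-\log p_d\sim J_A(t)d^2$, with $J_A$ given by \eqref{J}.
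\end{enumerate}
The lower tail $\mu\{\bar N_A<-c(d)\sqrt d\}$ also satisfies (1). It satisfies (2) with $I(-c/V)$ if $c<V/\sqrt\pi$.
\end{thm}

For $c>V/\sqrt\pi$ the lower tail is eventually zero. We do not treat the lower tail at $c=V/\sqrt\pi$, where the topology of $\R\mathcal L^d$ can force zeros. Point (3) is false for general open sets, see Remark \ref{open}.

\paragraph*{Sections with many real zeros}
Points (3) and (4) follow from a single formula, which is the main result of the paper. For functions on $\Sigma$ put
$$\square w=-\frac1{2\pi}(\Delta w)\,\omega,\qquad\langle u,w\rangle=\frac1{2\pi}\int_\Sigma(\nabla u\cdot\nabla w)\,\omega .$$
For elementary $A$ and $0\le t\le\ell$, define
\begin{equation}\label{J}
J_A(t)=\inf\Big\{\int w\,\omega+\frac12\langle w,w\rangle\ :\ w\in C^0\cap H^1,\ w\ge0,\ \omega+\square w\ge0,\ (\omega+\square w)(A)\ge t\Big\}.
\end{equation}

\begin{thm}\label{main}
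Let $A$ be elementary. There is $C$ such that, for all large $d$ and all integers $n$ with $C\sqrt d\le n\le\ell d-C$,
$$\Big|\log\mu\{N_A\ge n\}+d^2J_A\Big(\frac nd\Big)\Big|\le Cn\log\frac n{\sqrt d}.$$
If $A=\R\Sigma$, this holds up to the maximal value $n=\ell d$. Moreover $J_A(t)\sim\pi t^3/(6\Vol(A)^2)$ as $t\to0$.
\end{thm}

In particular, all zeros of $s$ are real with probability $\exp(-J_{\R\Sigma}(\ell)d^2+O(d\log d))$.

\paragraph*{Case of random polynomials}
A Kostlan polynomial $p=\sum_k\xi_k\binom dk^{1/2}X^k$, with independent standard Gaussians $\xi_k$, corresponds to the Fubini--Study metric on $\mathcal O(1)$.

\begin{cor}\label{kostlan}
For $C\sqrt d\le n\le d$, a Kostlan polynomial has at least $n$ real roots with probability
$$\exp\Big(-d^2J\Big(\frac nd\Big)+O\Big(n\log\frac n{\sqrt d}\Big)\Big),\qquad J(t)=\frac t4-\frac{1-t^2}8\log\frac{1+t}{1-t}.$$
Here $J(t)\sim t^3/6$ at $0$ and $J(1)=1/4$. The order of the error term is attained at $n=d$.
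\end{cor}

For these polynomials, a rate function at speed $\sqrt d$ was predicted by Schehr and Majumdar \cite{sm}.

\paragraph*{Complex zeros}
Theorem \ref{law} is a counterpart, with exact constants, of the Jancovici--Lebowitz--Manificat law for complex zeros \cite{nsv}. The energy in \eqref{J} is a form of the Zeitouni--Zelditch functional \cite{zz}, which governs the empirical measure of all complex zeros at speed $d^2$. See \cite{zel,dgw,wx} for complex sections over Riemann surfaces, and Butez \cite{but} for polynomials with real coefficients. Such large deviation principles give no information when $n=o(d)$. They give no lower bound when $n$ is of order $d$ either, because the weak topology does not distinguish real zeros from nearly real ones.

\paragraph*{Idea of the proof}
Theorem \ref{main} is proved in three steps.
\begin{enumerate}
\item We replace the constraint $w\ge0$ by an exponential penalty, in the spirit of \cite{ber}. We then construct a saddle point, made of a measure $\nu$ on $A$ and two functions $u$ and $\psi$.
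\item We estimate the determinant and the inverse of the covariance matrix of $s$ at the quantiles of $\nu$. Potentials are truncated at distance $n/d$, so each point costs $\log(n/\sqrt d)$ instead of $\log d$.
\item For the upper bound, we test the Poincar\'e--Lelong formula against $\psi$. This sharpens the method of \cite{gw}. For the lower bound, we ask the signs of $s$ to alternate at the quantiles.
\end{enumerate}
For bounded $c(d)$ we use a dyadic splitting, an idea of Tsirelson \cite{tsi}, and a stability argument in the style of Nazarov and Sodin \cite{ns}. Measurable sets are handled with the Kac--Rice formula, written in divided differences as in \cite{anc}, and Finner's inequality.

\paragraph*{Organization of the paper}
Section \ref{tools} collects the tools and Section \ref{var} studies $J_A$. In Section \ref{proofs} we prove the theorems, admitting three propositions. These are proved in Sections \ref{interp} and \ref{local}. Section \ref{interp} also treats the last values $n>\ell d-C$.

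\section{Definitions and main tools}\label{tools}

\subsection{Framework}
The degree $d$ is always large, and the constants $C,\kappa>0$ may change from line to line. We write $\int u\,\nu$ for the integral of $u$ against a measure $\nu$, and $d\,\omega$ always means $d$ times $\omega$. The distance is $\dist$ and the \emph{scaled} distance is $\rho=\sqrt d\,\dist$. The real locus is geodesic, being fixed by an isometry.

For a section $\sigma$ of $\mathcal L^d$, let $|\sigma|$ be its pointwise norm and let $\|\sigma\|^2=d\int|\sigma|^2\omega$. Zeros are unchanged by scaling, so we take $s$ to be a standard Gaussian vector for this norm. The Poincar\'e--Lelong formula reads
$$\square\log|\sigma|=d\,\omega-[\sigma=0].$$
Let $G$ be the symmetric Green function, with $\square G(\cdot,x)=\omega/\ell-\delta_x$. In a conformal chart $G-\log|z-x|$ is smooth, hence $G-\log\dist$ is Lipschitz. A measure of total variation $O(1)$ and density $O(d)$ has Green potential $O(\log d)$.

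\subsection{Bergman kernel}
The covariance $K_d$ of $s$ is the Bergman kernel for $\|\cdot\|$. Along an arc of $\R\Sigma$ we use a real unit frame and view $s$ as a real function of scaled arclength. We need the following estimates \cite{dlm,mm}, see also \cite[Section 3]{lp}.
\begin{enumerate}
\item[(B1)] The scaled derivatives of $K_d(x,y)$ of order $k\ge0$ are bounded by $C_ke^{-\kappa\rho(x,y)}$.
\item[(B2)] $K_d(z,z)\to1$ uniformly on $\Sigma$. On real arcs of bounded scaled length, $K_d(x,y)\to e^{-\pi(x-y)^2/2}$ with all derivatives, uniformly in the arc.
\end{enumerate}
By (B1), holomorphic sections satisfy
\begin{equation}\label{bern}
|\sigma|\le C\|\sigma\|,\qquad|\nabla\sigma|\le C\sqrt d\,\|\sigma\|.
\end{equation}

\subsection{Gaussian vectors}
\begin{lem}\label{gauss}
Let $Y$ be a centered Gaussian vector in $\R^m$ with invertible covariance $\Gamma$.
\begin{enumerate}
\item For $0<p<1$, $\E\prod|Y_j|^{-p}\le(\frac2{1-p})^m(\det\Gamma)^{-p/2}$.
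\item If $\Gamma\ge\mathrm{diag}(w_j^2)$ with $w_j>0$, the density of $Y$ is at least $(\det\Gamma)^{-1/2}\prod w_j$ times the centered Gaussian density with covariance $\mathrm{diag}(w_j^2)$.
\item If $Q$ is a non-negative quadratic form in a standard Gaussian vector, with eigenvalues at most $b$, then $\log\E e^{Q/4b}\le\E[Q]/2b$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), condition successively. A standard Gaussian $\xi$ satisfies $\E|\xi+x|^{-p}\le2/(1-p)$ for all $x$, and the conditional variances have product $\det\Gamma$. Point (2) follows from $\Gamma^{-1}\le\mathrm{diag}(w_j^{-2})$, and (3) by diagonalizing $Q$.
\end{proof}

\section{The rate function and its dual}\label{var}
In this section $A$ is elementary, $V=\Vol(A)$, $J=J_A$, and $\alpha$ is the length measure of $A$ divided by $V$.

\subsection{First properties}
\begin{lem}\label{cubic}
The function $J$ is finite, non-decreasing and convex on $[0,\ell]$, and $J(t)\sim\pi t^3/(6V^2)$ at $0$. In particular $\kappa t^3\le J(t)\le Ct^3$.
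\end{lem}
\begin{proof}
A non-negative solution of $\square w=\ell\alpha-\omega$ is admissible for all $t$. The constraints are linear in $(w,t)$ and the energy is convex. This gives the first assertions.

Let $y=\dist(\cdot,A)$ and let $r$ be small. The set $\{0<y<r\}$ consists of normal strips on both sides of $A$, where $\omega=(1+O(r^2))\,dx\,dy$, and of half discs at the endpoints. On this set $\Delta y\ge-Cr$. Hence $w=b(r-y)_+^2$, with $b=\pi/(1+Cr^2)$, satisfies $\omega+\square w\ge0$. On $A$ this measure is $2br/\pi$ times length. So $w$ is admissible for some $t\sim2rV$, and its energy is equivalent to
$$2V\int_0^r2\pi(r-y)^2dy=\frac{4\pi}3Vr^3\sim\frac{\pi t^3}{6V^2}.$$

Conversely, let $r=t/2V$ and let $w$ be admissible with energy $O(r^3)$. Put $f=-\nabla w\cdot\nabla y$. Integrating $(r-y)_+$ against $\omega+\square w$ gives
$$rt\le Vr^2+O(r^3)+\frac1{2\pi}\int_{y<r}f\,\omega .$$
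By Cauchy--Schwarz, removing the half discs and the factor $1+O(r^2)$ changes the last integral by $o(r^2)$. So $\iint f\,dx\,dy\ge(2\pi V-o(1))r^2$ on the strips. On almost every normal segment, since $w\ge0$,
$$\int_0^r\Big(w+\frac{f^2}{4\pi}\Big)dy\ge\int_0^r\Big(yf+\frac{f^2}{4\pi}\Big)dy\ge\int_0^r\big(rf-\pi(r-y)^2\big)dy .$$
The energy is therefore at least $(2\pi-\frac{2\pi}3-o(1))Vr^3$.
\end{proof}

\subsection{The penalized problem}
Call a positive measure $\nu$ \emph{regular} if $\nu(B(x,r))\le Cr^\gamma$ for some $C,\gamma>0$ and all balls. Its Green potential is then H\"older continuous and in $H^1$. For $a>0$ set
$$\mathcal E_a(w)=\frac12\langle w,w\rangle+a\int(w-1+e^{-w})\,\omega,\qquad\Phi_a(\nu)=\sup_{w\in C^0\cap H^1}\Big(\int w\,\nu-\mathcal E_a(w)\Big)\ge0 .$$

\begin{lem}\label{kw}
If $\nu$ is regular of mass $|\nu|<a\ell$, there is a unique $u=u_{a,\nu}\in C^0\cap H^1$ with
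\begin{equation}\label{eq}
\square u+a(1-e^{-u})\,\omega=\nu .
\end{equation}
It is non-negative, increases with $\nu$, and attains $\Phi_a(\nu)$. Every continuous integrable $w:\Sigma\to(-\infty,\infty]$ with $\square w+a(1-e^{-w})\omega\ge\nu$ satisfies $w\ge u$.
\end{lem}
\begin{proof}
Write $u=u_0+f$ with $\square u_0=\nu-|\nu|\omega/\ell$. The equation becomes
$$\square f+(a-|\nu|/\ell)\,\omega=ae^{-u_0}e^{-f}\omega .$$
Large constants are supersolutions and very negative constants are subsolutions. So there is a solution between them, as in \cite{kw}. For $w$ as in the statement, $u-w$ is strictly subharmonic where it is positive, so it has no positive maximum. This gives comparison, uniqueness, monotonicity and $u\ge u_{a,0}=0$. Finally, \eqref{eq} is the Euler--Lagrange equation of a concave functional.
\end{proof}

Testing each supremum with the other maximizer gives
\begin{equation}\label{sub}
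\int u_{a,\nu}\,(\nu'-\nu)\le\Phi_a(\nu')-\Phi_a(\nu)\le\int u_{a,\nu'}\,(\nu'-\nu).
\end{equation}

\subsection{A saddle point}
\begin{prop}\label{saddle}
Let $a$ be large and $2\sqrt a\le m\le a\ell-1$. There are $\theta>0$, a regular measure $\nu$ on $A$ of mass $m$, and $\psi\in C^0\cap H^1$ such that, with $u=u_{a,\nu}$ and $\beta=ae^{-u}\psi\,\omega$,
$$\square\psi=\nu-\beta,\qquad0\le u\le\psi\le\theta,\qquad\psi=\theta\ \text{ on }A.$$
Moreover, with $E=\mathcal E_a(u)$ and with $C$ and $\gamma\in(0,1)$ independent of $a$ and $m$,
\begin{gather}
\nu(B(x,r))\le C\theta(r\sqrt a)^\gamma\quad\text{for }r\le a^{-1/2},\qquad\theta\le C\frac{m^2}a\log\frac{m^2}a,\label{frost}\\
0\le E-\Big(\theta m-a\int\psi\,\omega-\Phi_a(\nu)\Big)\le4m\log(e+\theta),\label{gap}\\
a^2J(m/a)\le E+m,\qquad b^2J(k/b)\ge\theta k-b\int\psi\,\omega-\Phi_a(\nu)\quad(b\ge a,\ 0\le k\le b\ell).\label{dual}
\end{gather}
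\end{prop}
\begin{proof}
\emph{Step 1: a linear problem.} Let $\mathcal C$ be the closed convex set of continuous functions $q:\Sigma\to[0,1]$ with $a\int q\,\omega=a\ell-m$. For $q\in\mathcal C$, let $\varphi$ be the capacitary potential of $A$, that is, the minimizer of $\langle\varphi,\varphi\rangle+a\int q\varphi^2\omega$ subject to $\varphi\ge1$ on $A$. Then $0\le\varphi\le1$, and $\nu_q=\square\varphi+aq\varphi\,\omega$ is a non-zero positive measure on $A$. The function $\varphi$ is continuous because arcs are regular for the Dirichlet problem.

For $x\in A$ let $T(r)=\sup_{B(x,r)}(1-\varphi)$. We have $\Delta(1-\varphi)\ge-2\pi a$, and for small $r$ the set $A$ joins $x$ to $\partial B(x,r)$. Beurling's projection theorem gives
$$T(r/2)\le(1-\kappa)T(r)+Car^2 .$$
By iteration, $T(r)\le C(r\sqrt a)^\gamma$. Testing $\nu_q$ against a cutoff function gives $\nu_q(B(x,r))\le CT(2r)+Car^2$. Put
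$$\theta=m/|\nu_q|,\qquad\nu=\theta\nu_q,\qquad\psi=\theta\varphi,\qquad\beta=aq\psi\,\omega.$$
Then $\square\psi=\nu-\beta$, so $\beta$ has mass $m$, and the first bound in \eqref{frost} holds.

The probability measure $\alpha'=aq\,\omega/(a\ell-m)$ has density at most $a$, and $\int\psi\,\alpha'\le m$. The Green potential of $\alpha-\alpha'$ is $O(\log a)$, so $\int\psi\,(\alpha-\alpha')=O(m\log a)$. Since $\int\psi\,\alpha=\theta$, we get
\begin{equation}\label{crude}
\theta\le Cm\log a .
\end{equation}

\emph{Step 2: a fixed point.} Integrating \eqref{eq} shows that $q\mapsto e^{-u_{a,\nu}}$ maps $\mathcal C$ to itself. By Step 1, the potentials of the measures $\nu$ are bounded in a H\"older space, uniformly in $q$. By the proof of Lemma \ref{kw}, so are the functions $u_{a,\nu}$. The image is therefore relatively compact. The map is continuous: if $q$ converges uniformly, then $\varphi$ converges in $H^1$ by coercivity, $\nu$ converges weakly, and $u_{a,\nu}$ converges by compactness and uniqueness.

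Schauder's theorem gives $q=e^{-u}$. Since $ue^{-u}\le1-e^{-u}$, we have $\square(u-\psi)+ae^{-u}(u-\psi)\omega\le0$. Hence $u\le\psi$ by the maximum principle.

\emph{Step 3: duality.} Computing $\langle u,\psi\rangle$ in two ways gives
$$\int u\,\nu-\int u\,\beta=\theta m-a\int\psi\,\omega+m.$$
As $E=\int u\,\nu-\Phi_a(\nu)$, the middle term of \eqref{gap} equals $m+\int u\,\beta$. Let $l=\log(e+\theta)$. From $a\int(1-e^{-u})\omega=m$ we get $a\,\omega\{u>l\}\le2m$. Thus
$$\int u\,\beta\le lm+2m\theta le^{-l}\le3lm,$$
which proves \eqref{gap}.

The function $u/a$ is admissible for $J(m/a)$, and $a\int u\,\omega+\frac12\langle u,u\rangle=E+m$. If $w/b$ is admissible for $J(k/b)$, then
$$b\int w\,\omega+\frac12\langle w,w\rangle\ge\mathcal E_a(w)\ge\int w\,\nu-\Phi_a(\nu),$$
$$\int w\,\nu\ge\int w\,\square\psi=\int\psi\,\square w\ge\theta k-b\int\psi\,\omega .$$
This proves \eqref{dual}. If $2m\le a\ell$, take $b=a$ and $k=2m$. By \eqref{gap} and Lemma \ref{cubic} we obtain $\theta m-4m\log(e+\theta)\le Cm^3/a$, so $\theta\le Cm^2/a$. If $2m>a\ell$, the second bound in \eqref{frost} follows from \eqref{crude}.
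\end{proof}

\section{Proof of the main theorems}\label{proofs}

\subsection{The covariance matrix at the quantiles}\label{setup}
Let $A$ be elementary. Cut each circle of $\R\Sigma$ at one point. Choose a continuous real unit frame on each resulting interval, and place these intervals end to end. Then $A$ consists of $k_A$ intervals. Put
$$\lambda=n/\sqrt d,\qquad\eps=C_0\lambda^{-2},\qquad a=(1-\eps)d,\qquad b=(1+2\eps)d,$$
where $C_0$ is a large constant fixed in Section \ref{interp}. We assume $\lambda\ge\lambda_0$ and $n\le\ell d-k_0$, with $\lambda_0$ and $k_0$ large in terms of $C_0$. Let $m$ be $n$ or $n+k_A$. Since $\eps$ is small and $\eps d=C_0d^2/n^2$, we have $2\sqrt a\le m\le a\ell-1$.

Take $\theta,\nu,\psi,u,\beta,E$ from Proposition \ref{saddle}. Then $\theta\le C\lambda^2\log\lambda\le\lambda^3$ and $E\le\theta m$. As $\lambda^2\le\ell n$, the numbers $\theta$, $\eps\theta m$ and $\eps E$ are $O(n\log\lambda)$. By \eqref{gap}, so is $(d-a)\int\psi\,\omega$. Therefore
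\begin{equation}\label{val}
\theta n-d\int\psi\,\omega-\Phi_a(\nu)=E+O(n\log\lambda),\qquad d^2J(n/d)=E+O(n\log\lambda).
\end{equation}
The second estimate follows from the first, from \eqref{dual}, and from $d^2J(n/d)\le(d/a)^2(E+m)$.

Let $x:(0,m)\to A$ be the quantile function of $\nu$, which pushes Lebesgue measure to $\nu$. For $\tau\in(0,1)$ put
$$x_j=x(j-1+\tau),\qquad1\le j\le m,$$
and let $\Gamma$ be the covariance matrix of $(s(x_1),\dots,s(x_m))$. Let $\delta(\tau)$ be the distance from $\tau+\mathbb Z$ to the set of cumulated $\nu$-masses of the circles, including $0$. Put $H=\lambda/\delta(\tau)$, so that $\int_0^1\log H\,d\tau=O(\log\lambda)$.

\begin{prop}\label{gram}
For almost every $\tau$ we have $\Gamma\ge H^{-C}\mathrm{diag}(e^{-2u(x_j)})$. Moreover
$$\Phi_b(\nu)-Cn\log\lambda\le-\frac12\int_0^1\log\det\Gamma\,d\tau\le\Phi_a(\nu)+Cn\log\lambda .$$
\end{prop}

This is proved in Section \ref{interp}. Set $\Pi(\tau)=(\det\Gamma)^{-1/2}\prod_je^{-u(x_j)}$. Since $\Phi_b(\nu)\ge\int u\,\nu-(b/a)E$, the proposition gives
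\begin{equation}\label{Pi}
\int_0^1\log\Pi\,d\tau\ge-E-Cn\log\lambda .
\end{equation}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{kostlan}}
\begin{proof}[Proof of Theorem \ref{main} for $n\le\ell d-k_0$]
By \eqref{val} and Lemma \ref{cubic}, it suffices to show that $\log\mu\{N_A\ge n\}=-E+O(n\log\lambda)$.

\emph{Lower bound.} Take $m=n+k_A$. If the signs of the $s(x_j)$ alternate, then $N_A\ge n$. By Proposition \ref{gram} and Lemma \ref{gauss}(2), this has probability at least $H^{-Cm}\Pi$. Take logarithms, integrate in $\tau$ and use \eqref{Pi}.

\emph{Upper bound.} Take $m=n$. Since $\psi\ge0$ and $\psi=\theta$ on $A$, the Poincar\'e--Lelong formula gives
$$\theta N_A\le d\int\psi\,\omega+X+Y,\qquad X=-\int\log|s|\,\nu,\qquad Y=\int\log|s|\,\beta .$$
The formula applies to $\psi$ by Fubini's theorem, because $\nu$ and $\beta$ have continuous potentials. Let $p=1-\eps$ and $k=p^2/\eps$. By the inequalities of Markov and H\"older,
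$$\log\mu\{N_A\ge n\}\le-p^2\Big(\theta n-d\int\psi\,\omega\Big)+p\log\E e^{pX}+\eps\log\E e^{kY}.$$
The variable $X$ is the mean over $\tau$ of $-\sum_j\log|s(x_j)|$. H\"older's inequality, Lemma \ref{gauss}(1) and Proposition \ref{gram} give
$$\log\E e^{pX}\le\int_0^1\log\E\prod_j|s(x_j)|^{-p}\,d\tau\le p\,\Phi_a(\nu)+Cn\log\lambda .$$
Next let $Q=\int|s|^2\beta$. Then $Q\le\lambda^3\|s\|^2$ and $\E[Q]\le Cn$. By Jensen's inequality and the bound $x^r\le r^re^x$,
$$e^{kY}\le(Q/n)^{kn/2}\le(2k\lambda^3)^{kn/2}e^{Q/4\lambda^3}.$$
Lemma \ref{gauss}(3) gives $\eps\log\E e^{kY}\le Cn\log\lambda$. By \eqref{val}, we obtain $\log\mu\{N_A\ge n\}\le-p^2E+Cn\log\lambda$. This suffices, since $\eps E=O(n\log\lambda)$.
\end{proof}

The remaining values of $n$ are treated in Section \ref{total}.

\begin{proof}[Proof of Corollary \ref{kostlan}]
Use a coordinate $e^{y+i\phi}$ in which the real locus is $\{y=0\}$. Then $\omega=dy\,d\phi/(4\pi\cosh^2y)$. By convexity we may restrict \eqref{J} to even functions of $y$. Their energy is $\int_0^\infty(w/\cosh^2y+w'^2)\,dy$. The mass that $\omega+\square w$ gives to the band of half-width $y$ is $\tanh y-2w'(y)$, so
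$$-w'\ge\tfrac12(t-\tanh y).$$
Both terms of the energy are thus minimized by the admissible function $w=\frac12\int_{|y|}^\infty(t-\tanh)_+$. An integration by parts gives
$$J(t)=\frac14\int_0^t\frac{t^2-x^2}{1-x^2}\,dx,$$
which is the stated function.

For the last assertion, evaluate the homogenized polynomial at the $d$ points of the unit circle with angles $\pi j/d$. The covariance $(\cos^d(\pi(i-j)/d))_{i,j}$ has eigenvalues proportional to $2$ and to $\binom dk$, $0<k<d$. Alternating signs force $d$ real roots. By Lemma \ref{gauss}(2) and Stirling's formula, they occur with probability at least
$$2^{-d}\prod_k\binom dk^{-1/2}=\exp\Big(-\frac{d^2}4+\frac{d\log d}4+O(d)\Big).\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{conc} and \ref{law}}
We say that a centered random variable $Y$ has \emph{size} $\mathfrak s$ if
$$\log\E e^{\theta Y}\le\mathfrak s(\theta^2+\theta^4)\qquad\text{for all }\theta\in\R.$$
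Sizes add under independent sums and are preserved by conditional expectation. By H\"older's inequality, any sum of variables of sizes $\mathfrak s_l$ has size $\sum\mathfrak s_lp_l^{-3}$, whenever $p_l>0$ and $\sum p_l\le1$.

Divide each component of an elementary set into equal arcs of scaled length $1+o(1)$, called \emph{cells}. Number them consecutively, one component after another. A \emph{block} is a set of consecutive cells. The next two propositions are proved in Section \ref{local}.

\begin{prop}\label{split}
Let $A$ be elementary and let $L\le\sqrt d$ be a power of $2$. Group the cells into blocks $B_i$ of $L$ cells, the last one possibly shorter. On an extension of the probability space,
$$N_A=\sum_i\tilde N_i+Y_L,$$
where the $\tilde N_i$ are independent, $\tilde N_i$ has the law of $N_{B_i}$, and $Y_L$ has size $C\sqrt d/L$. Moreover $\E e^{\theta\tilde N_i}\le e^{CL\theta^2}$ for $\theta\ge1$. The constant does not depend on $L$.
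\end{prop}

\begin{prop}\label{meas}
For every measurable $A$ of volume $V$, with constants independent of $A$,
$$\log\E e^{\theta\bar N_A}\le C\theta^2\sqrt{Vd}\quad(|\theta|\le\kappa),\qquad\log\E e^{\theta N_A}\le e^{C\theta^2}\sqrt{Vd}\quad(\theta\ge1).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{conc}]
Let $c_1$ be a large constant. For $c\ge c_1$ the event implies $\#Z_s\ge c\sqrt d$, and we apply Theorem \ref{main} with $J_{\R\Sigma}(t)\ge\kappa t^3$. For $c\le c_1$, apply Markov's inequality and Proposition \ref{meas}, with $\pm\theta$ a small multiple of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Point (4) follows from Theorem \ref{main} and the continuity of $J_A$ on $(0,\ell)$. Theorem \ref{main} also gives (3) for elementary sets. A set with negligible boundary lies between two elementary sets of almost equal volume, so (3) follows in general.

We prove (1) and (2), first for elementary $A$. Let $s_\infty$ be the centered Gaussian process with covariance $e^{-\pi(x-y)^2/2}$. Let $N(L)$ be its number of zeros in $[0,L]$, which has mean $L/\sqrt\pi$. Put $S_L=\bar N_A-Y_L$ and
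$$\Lambda^d(\theta)=\frac{\log\E e^{\theta\bar N_A}}{V\sqrt d},\qquad\Lambda^d_L(\theta)=\frac{\log\E e^{\theta S_L}}{V\sqrt d},\qquad\Lambda_L(\theta)=\frac{\log\E e^{\theta(N(L)-L/\sqrt\pi)}}L .$$
By (B2), $s$ converges to $s_\infty$ in law in $C^1$ on arcs of bounded scaled length. Almost surely $s_\infty$ has simple zeros and does not vanish at $0$ or $L$. So, for fixed $L$, all but boundedly many $\tilde N_i$ converge in law to $N(L)$, uniformly in $i$. Their exponential moments are bounded. Hence $\Lambda^d_L\to\Lambda_L$ locally uniformly, with all derivatives.

Proposition \ref{split} with $L=1$ shows that $\bar N_A$ has size $C\sqrt d$, and then so does every $S_L$. All our functions are therefore convex and lie between $0$ and $C(\theta^2+\theta^4)$. In particular they are locally uniformly Lipschitz. For $p\in(0,1)$, H\"older's inequality gives
\begin{equation}\label{holder}
\Lambda^d(\theta)\le p\Lambda_L^d(\theta/p)+C_p(\theta^2+\theta^4)/L,
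\end{equation}
and the same holds with $\Lambda^d$ and $\Lambda^d_L$ exchanged. Let $d\to\infty$, then $L\to\infty$, then $p\to1$. We find that $\Lambda_L$ converges to a function $\Lambda$, which is universal, and that
\begin{equation}\label{lim}
\Lambda^d(\theta)\to\Lambda(\theta),\qquad\Lambda^d(\theta_d)/\theta_d^2\to\tfrac12\lim_L\Lambda_L''(0)\quad\text{whenever }0\ne\theta_d\to0 .
\end{equation}
Taking $A=\R\Sigma$ and $\theta_d\to0$ fast enough identifies the last limit with $M/2$. The G\"artner--Ellis theorem \cite{dz}, at speed $c(d)^2\sqrt d$, now gives (1) for both tails.

Let $I$ and $I_L$ be the Legendre transforms of $\Lambda$ and $\Lambda_L$. We claim that $\bar N_A/(V\sqrt d)$ satisfies the large deviation principle with speed $V\sqrt d$ and rate $I$. The upper bound follows from \eqref{lim}. As $\Lambda_L$ is smooth, $S_L/(V\sqrt d)$ satisfies the principle with rate $I_L$. By Wijsman's theorem \cite[Theorem 11.34]{rw}, every $x$ is a limit of points $x_L$ with $\limsup I_L(x_L)\le I(x)$. Finally, for every $\delta>0$, the size of $Y_L$ gives
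\begin{equation}\label{good}
\lim_{L\to\infty}\limsup_{d\to\infty}d^{-1/2}\log\mathbb P\{|Y_L|>\delta\sqrt d\}=-\infty .
\end{equation}
These three facts give the lower bound on every neighborhood of $x$, and the claim follows.

Since $\Lambda\le C(\theta^2+\theta^4)$, the function $I$ vanishes only at $0$. It is finite on $[0,\infty)$ by the lower bound in Theorem \ref{main}. Slepian's inequality gives $\mathbb P\{N(L)=0\}\ge\mathbb P\{s_\infty>0\text{ on }[0,1]\}^L$, so $I(-1/\sqrt\pi)<\infty$. By convexity, $I$ is continuous on $(-1/\sqrt\pi,\infty)$. This proves (2) for both tails.

For measurable $A$, choose elementary sets $A'$ with $\Vol(A\triangle A')\to0$. Apply Proposition \ref{meas} to $A\setminus A'$ and $A'\setminus A$. Its first bound transfers the second limit of \eqref{lim} from $A'$ to $A$, as in \eqref{holder}. Its second bound gives \eqref{good} for $\bar N_A-\bar N_{A'}$, with $\Vol(A\triangle A')\to0$ in place of $L\to\infty$. As $I$ is continuous, this transfers (2).
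\end{proof}

\begin{oss}\label{open}
Let $A_k$ consist of $k$ equally spaced arcs of length $k^{-3}$ on each circle of $\R\Sigma$. Concentrating the length measure of each circle uniformly on these arcs changes its potential by $O(k^{-1}\log k)$. Make this change in the test function of Lemma \ref{cubic} for $\R\Sigma$, and add a constant $o(1)$ to keep it non-negative. This gives
$$\limsup_{k\to\infty}J_{A_k}(t)\le(1+o(1))\frac{\pi t^3}{6\Vol(\R\Sigma)^2}\qquad(t\to0).$$
The union $A$ of the interiors of the $A_k$, $k\ge k_1$, has volume $O(1/k_1)$. For large $k_1$, Theorem \ref{main} and a diagonal argument show that point (3) fails for $A$ when $c(d)/\sqrt d\to0$ slowly enough.
\end{oss}

\section{Interpolation and proof of Proposition \ref{gram}}\label{interp}
We keep the notation of Section \ref{setup}. For $0\le j\le m$, let $D_j=\sum_{l\le j}\delta_{x_l}$, and let $\nu_j$ be the image under $x$ of Lebesgue measure on $(0,j)$. If $|i-j|\le1$, then $|D_i(U)-\nu_j(U)|\le3$ for every arc $U$ of $\R\Sigma$.

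Put $\eta=H^{-C_1}/\sqrt d$. For $C_1$ large, the following properties hold.
\begin{itemize}
\item We have $\nu(B(z,r))\le(r/\eta)^\gamma$ for $r\le\eta$, by \eqref{frost}.
\item The points $x_j$ are $4\eta$-separated. Indeed, an arc containing two of them has mass at least $\delta(\tau)$.
\item Each $u_{a,\nu_j}$ oscillates by at most $1$ on balls of radius $\eta$. Indeed $0\le u_{a,\nu_j}\le u\le\lambda^3$. By \eqref{eq}, \eqref{frost} and interior estimates, its scaled $C^{\gamma/2}$ norm is $O(\lambda^3)$.
\end{itemize}

\subsection{A truncated potential}
\begin{lem}\label{disc}
If $C_0$ is large and $|i-j|\le1$, there is a continuous $g:\Sigma\to[-\infty,\infty)$ with
$$\square g=\nu_j-D_i+f\omega,\qquad|f|\le\eps d/4,\qquad g=\log\min(1,\rho(\cdot,D_i))+O(\log H).$$
\end{lem}
\begin{proof}
Let $r=r_0n/(\ell d)$, where $r_0$ is small and depends only on $(\Sigma,\omega)$. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
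$$G_r(z,x)=\chi\big(\dist(z,x)/r\big)\,(G(z,x)-\log r),\qquad g(z)=\int G_r(z,\cdot)\,(D_i-\nu_j).$$
Then $\square G_r(\cdot,x)=-\delta_x+f_r(\cdot,x)\omega$. The function $f_r$ is supported in $\{\dist\le r\}$ and has gradient $O(r^{-3})$.

By integration by parts, a function supported in an arc has integral against $D_i-\nu_j$ at most three times its total variation. Hence $|f|\le Cr^{-2}\le C'd/\lambda^2$, where $C'$ depends only on $(\Sigma,\omega)$. We take $C_0\ge4C'$.

Write $G_r=G'+G''$ with $G''=\log\min(1,\dist/\eta)$. The gradient of $G'$ is $O(1/\max(\dist,\eta))$. Its variation along $\R\Sigma$, and thus its contribution to $g$, is $O(\log(r/\eta))=O(\log H)$. The first property of $\eta$ gives $\int G''(z,\cdot)\,\nu_j=O(1)$. The second gives $\int G''(z,\cdot)\,D_i=\log\min(1,\dist(z,D_i)/\eta)$.
\end{proof}

\subsection{Sections with prescribed values}
\begin{lem}\label{sections}
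Let $|i-j|\le1$ and $v=u_{a,\nu_j}$.
\begin{enumerate}
\item For every $y\in\R^i$ there is a real holomorphic section $\sigma$ with $\sigma(x_l)=y_l$ for $l\le i$ and
$$\|\sigma\|^2+\sup_\Sigma|\sigma|^2e^{2v}\le H^C\sum_ly_l^2e^{2v(x_l)}.$$
\item Every holomorphic section vanishing on $D_i$ satisfies $|\sigma|\le H^Ce^{-u_{b,\nu_j}}\|\sigma\|$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $g$ from Lemma \ref{disc}. The singular metric $|\cdot|^2e^{2(v-g)}$ has curvature
$$d\,\omega+\square v-\square g\ge\tfrac34\eps d\,\omega .$$
We have $\eps d\ge C_0/\ell^2$. So for $C_0$ large, the curvature remains at least $\frac12\eps d\,\omega$ after twisting by the anticanonical bundle. By the H\"ormander--Demailly theorem \cite{dem}, for a smooth section $\sigma_0$ we can solve $\bar\partial\sigma_1=\bar\partial\sigma_0$ with
$$\int|\sigma_1|^2e^{2(v-g)}\omega\le\frac C{\eps d}\int|\bar\partial\sigma_0|^2e^{2(v-g)}\omega .$$
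Take $\sigma_0=\sum y_l\chi_l\mathbf e_l$. Here $\chi_l$ is a cutoff supported in $B(x_l,\eta)$ and equal to $1$ on $B(x_l,\eta/2)$. The holomorphic frame $\mathbf e_l$ has norm $O(1)$ on this ball and equals the unit frame at $x_l$.

On the support of $\bar\partial\sigma_0$ we have $g\ge-C\log H$, and $g\le C\log H$ everywhere. So $\sigma=\sigma_0-\sigma_1$ is holomorphic and
$$d\int|\sigma|^2e^{2v}\omega\le H^C\sum_ly_l^2e^{2v(x_l)}.$$
As $e^{-2g}$ is not integrable at $x_l$, we have $\sigma(x_l)=y_l$. By uniqueness, $v$ is invariant under $c_\Sigma$, so we may replace $\sigma$ by its real part. The bound on $\|\sigma\|$ follows from $v\ge0$. The pointwise bound follows from the mean value inequality on balls of radius $\eta$.

(2) Let $\|\sigma\|=1$. By \eqref{bern}, $|\sigma|\le C\min(1,\rho(\cdot,D_i))$. Hence $w=-\log|\sigma|+g+C\log H$ is at least $\log(1/\eps)$ if $C$ is large. Then
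$$\square w+b(1-e^{-w})\omega\ge\nu_j+\big((1+2\eps)(1-\eps)-1-\eps/4\big)d\,\omega\ge\nu_j .$$
Lemma \ref{kw} gives $w\ge u_{b,\nu_j}$. We conclude using $g\le C\log H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gram}]
The least value of $\|\sigma\|^2$ among real sections with $\sigma(x_l)=y_l$ for all $l$ is $y^T\Gamma^{-1}y$. So the matrix inequality follows from Lemma \ref{sections}(1) with $i=j=m$.

Next, $\det\Gamma=\prod\varsigma_j^2$, where $\varsigma_j$ is the standard deviation of $s(x_j)$ given the previous values. It equals the maximum of $|\sigma(x_j)|$ over real sections of norm $1$ vanishing on $D_{j-1}$. Apply point (1) to $(D_j,\nu_{j-1})$ and point (2) to $(D_{j-1},\nu_j)$. This gives
$$u_{b,\nu_j}(x_j)-C\log H\le-\log\varsigma_j\le u_{a,\nu_{j-1}}(x_j)+C\log H .$$
For uniform $\tau$, the point $x_j$ has law $\nu_j-\nu_{j-1}$. Integrate in $\tau$, apply \eqref{sub} and sum over $j$.
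\end{proof}

\subsection{Sections with only real zeros}\label{total}
\begin{proof}[End of the proof of Theorem \ref{main}]
Let $A=\R\Sigma$, and use the construction with $n=m=\ell d-k_0$. Now $\eps d=O(1)$ and $d\le H^C$. By monotonicity and the case already proved, it is enough to show that
$$d^2J(\ell)\le E+Cd\log d,\qquad\log\mu\{\#Z_s=\ell d\}\ge-E-Cd\log d .$$
The measure $(d-a+ae^{-u})\omega$ has mass $k_0$ and density at most $d$. So the equation $\square w=k_0\alpha-(d-a+ae^{-u})\omega$ has a solution with $0\le w\le C\log d$. We have $d\,\omega+\square(u+w)=\nu+k_0\alpha$, so $(u+w)/d$ is admissible for $J(\ell)$. Each of $d\int w\,\omega$, $\langle w,u\rangle$ and $\langle w,w\rangle$ is $O(d\log d)$. This proves the first bound.

\emph{The shape of a section vanishing on $D=D_m$.} Let $\sigma$ have divisor $D+D'$, so that $\deg D'=k_0$. Take $g$ from Lemma \ref{disc} with $i=j=m$. Then
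$$\square\Big(\log|\sigma|+u-g-\sum_{x\in D'}G(\cdot,x)\Big)=\big(ae^{-u}+O(1)\big)\omega .$$
The function in brackets therefore has oscillation $O(\log d)$. It follows that
\begin{equation}\label{shape}
|\sigma(z)|=H^{O(1)}\|\sigma\|\,e^{-u(z)}\,\dist(z,D)\prod_{x\in D'}\dist(z,x).
\end{equation}
To identify the constant factor as $H^{O(1)}\|\sigma\|$, we use $u\ge0$ in one direction. In the other we use \eqref{bern} at a point where $e^{-u}\ge1/(2a\ell)$ and the distance to $D+D'$ is at least $d^{-2}$. Such a point exists because $a\int e^{-u}\omega\ge1$.

\emph{A model section.} For $k_0$ large, every real divisor of degree $k_0$ is linearly equivalent to a sum of distinct real points. This follows from \cite[Corollary 2.10]{sch} and a result of Bardet, see \cite[Section 1]{lmp}. Take also $k_0$ at least twice the genus. Then every real line bundle of degree $k_0$ has a real section $\sigma_1$ with only simple real zeros, and a real section $\sigma_2$ vanishing at none of them.

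For $|t|\le\kappa$, the zeros of $\sigma_1+t\sigma_2$ are real, $\kappa$-separated, and move with speed at least $\kappa$. The constant $\kappa$ can be taken independent of the bundle, because the spaces of sections form a vector bundle over the compact real locus of $\mathrm{Pic}^{k_0}(\Sigma)$. Apply this to $\mathcal L^d(-D)$. Outside a set of $t$ of measure $O(1/d)$, the zeros are at distance at least $d^{-2}$ from $D$.

We obtain a real section $\sigma_0$ of $\mathcal L^d$, of norm $1$, whose $\ell d$ zeros are real and $H^{-C}$-separated. By \eqref{shape}, there are $\ell d$ disjoint arcs on which $\sigma_0$ changes sign and at whose ends $|\sigma_0|>H^{-C_2}e^{-u}$. Let $\mathcal B$ be the set of real sections with $|\sigma|\le H^{-C_2}e^{-u}$ on $\Sigma$. Every section in $\sigma_0+\mathcal B$ has $\ell d$ real zeros. As $\mathcal B$ is symmetric, $\mu(\sigma_0+\mathcal B)\ge e^{-1/2}\mu(\mathcal B)$.

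\emph{The measure of $\mathcal B$.} Let $s_D$ be the orthogonal projection of $s$ onto the sections vanishing on $D$. This space has bounded dimension, and $s_D$ is independent of the $s(x_j)$. Consider the event
$$\|s_D\|\le H^{-C_3},\qquad|s(x_j)|\le H^{-C_3}e^{-u(x_j)}\quad\text{for all }j.$$
By Lemma \ref{gauss}(2), its probability is at least $H^{-O(d)}\Pi$. On this event, let $\sigma$ interpolate the $s(x_j)$ as in Lemma \ref{sections}(1). Then $\|s-s_D\|\le\|\sigma\|\le H^{C-C_3}$ and $|\sigma|\le H^{C-C_3}e^{-u}$. Applying \eqref{shape} to $s-\sigma$ shows that $s\in\mathcal B$ if $C_3$ is large. The second bound now follows from \eqref{Pi}.
\end{proof}

\section{Local estimates and proof of Propositions \ref{split} and \ref{meas}}\label{local}
Denote the cells by $U_j$, and put $N_S=\sum_{j\in S}N_{U_j}$ for a set $S$ of cells. Fix a large $R_0$. Color the cells with a bounded number of colors, so that cells of one color are at scaled distance at least $R_0$.

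For one point $\underline x=x$, or two points $\underline x=(x,x')$, in a cell, define by divided differences
$$\ev_xs=(s(x),s'(x)),\qquad\ev_{(x,x')}s=(s[x],s[x,x'],s[x,x',x],s[x,x',x,x']).$$
These vectors are controlled by the $C^3$ norm. For $s_\infty$ they are non-degenerate, even when $x=x'$, since $s_\infty$ has a spectral density. By (B2), compactness and (B1), for $R_0$ large and $S$ of one color,
\begin{equation}\label{cov}
\kappa\le\mathrm{Cov}\big((\ev_{\underline x_j}s)_{j\in S}\big)\le C\qquad\text{for all }\underline x_j\text{ in }U_j .
\end{equation}

\subsection{Exponential moments}
\begin{lem}\label{exp}
For every set $S$ of cells and every $\theta\ge1$, we have $\E e^{\theta N_S}\le e^{C\theta^2|S|}$.
\end{lem}
\begin{proof}
As $N_S\le\ell d$, we may assume $\theta\le\kappa d$. Let $R=C_4\sqrt\theta$, and let $\Omega$ be the scaled $R$-neighborhood of the cells of $S$. Its scaled area is $O(R^2|S|)$. Test the Poincar\'e--Lelong formula against a cutoff supported in $\Omega$, equal to $1$ on these cells, with scaled Laplacian $O(R^{-2})$. This gives
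$$\theta N_S\le C\theta R^2|S|+\delta d\int_\Omega|s|^2\omega+\delta d\int_\Omega\log^-|s|\,\omega,$$
where $\delta=O(C_4^{-2})$ is as small as we wish. By Cauchy--Schwarz we may treat the two integrals separately. The first is handled by Lemma \ref{gauss}(3).

For the second, cover $\Omega$ by $O(R^2|S|)$ scaled unit balls with $1$-separated centers. Color them with boundedly many colors, so that balls of one color are far from each other and from each other's conjugates. For small $\delta$, the inequalities of H\"older and Jensen reduce the claim to
$$\E\prod_{i=1}^k\max(1,|s(z_i)|^{-1/2})\le C^k$$
for points $z_i$ in distinct balls of one color. By (B2), one real coordinate $Y_i$ of $s(z_i)$ has variance at least $1/3$. By (B1), applied to $(z_i,z_j)$ and $(z_i,c_\Sigma z_j)$, the covariance of $(Y_i)$ is at least $\frac14\mathrm{Id}$. Successive conditioning gives the bound.
\end{proof}

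\subsection{Splitting}
Realize $s$ as the Bergman projection of a white noise on the real $L^2$ sections of $\mathcal L^d$. Assign each point of $\Sigma$ to its nearest cell, the first one in case of a tie. For a block $B$, let $\Sigma_B$ be the $c_\Sigma$-invariant set of points assigned to its cells. Let $s_B$ be the section obtained by resampling the noise outside $\Sigma_B$. It has the law of $s$.

\begin{lem}\label{leak}
The variable $N_B(s)-N_B(s_B)$ has size $C$, uniformly in $B$.
\end{lem}
\begin{proof}
We may assume that $B$ does not contain all cells. For $j\in B$ let $r_j=\rho(U_j,\Sigma\setminus\Sigma_B)$. This is at least half the scaled distance from $U_j$ to the cells outside $B$. So at most $C(1+r)$ indices have $r_j\le r$.

Let $\zeta=s-s_B$. By (B1), the covariances of $\zeta,\zeta',\zeta''$ at $x\in U_i$ and $y\in U_j$ are bounded by
$$Cd\int_{\Sigma\setminus\Sigma_B}e^{-\kappa\rho(x,\cdot)-\kappa\rho(y,\cdot)}\omega\le C\delta_i^2\delta_j^2e^{-\kappa'\rho(x,y)},\qquad\delta_j=e^{-\kappa'r_j}.$$
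By Schur's test, for $S\subset B$ the quadratic forms $\sum_S\delta_j^{-4}\|\zeta\|_{H^2(U_j)}^2$ and $\sum_S\|s\|^2_{H^3(U_j)}$ have eigenvalues $O(1)$. Their means are $O(|S|)$.

Call $j$ \emph{bad} if one of the following holds:
\begin{itemize}
\item $\|\zeta\|_{C^1(U_j)}\ge\delta_j$;
\item $\|s\|_{C^2(U_j)}\ge\delta_j^{-1/2}$;
\item $|s|\le\delta_j$ at an end of $U_j$;
\item $\max(|s|,|s'|)\le2\delta_j$ at a point of a fixed $\delta_j^{3/2}$-net of $U_j$, with $O(\delta_j^{-3/2})$ points.
\end{itemize}
If $j$ is not bad, then $\max(|s|,|s'|)>\delta_j$ on $U_j$. The functions $s-t\zeta$, $0\le t\le1$, then have no multiple zero in $U_j$ and no zero at its ends. So $s$ and $s_B$ have the same number of zeros in $U_j$.

For $S$ of one color, a given condition holds on all of $S$ with probability at most $\prod_SC\delta_j^{1/2}$. For the first two conditions, this follows from the Sobolev inequality and Lemma \ref{gauss}(3). For the last two, it follows from \eqref{cov} and a union bound. For arbitrary $S$, sum over the $4^{|S|}$ choices of conditions, and take the geometric mean of the bounds over conditions and colors. This gives
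$$\mathbb P\{\text{all }j\in S\text{ are bad}\}\le\prod_{j\in S}Ce^{-\kappa r_j}.$$
Now sum over the possible sets of bad indices, using Cauchy--Schwarz and Lemma \ref{exp} for $s$ and $s_B$. For $\theta\ge1$ we get
$$\E e^{\theta|N_B(s)-N_B(s_B)|}\le\prod_{j\in B}\big(1+e^{C\theta^2-\kappa r_j}\big)\le e^{C\theta^4}.$$
For $|\theta|\le1$, use the bound $\E e^{\theta Y}\le1+\theta^2\E e^{|Y|}$, valid for centered $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Let $N_B^*$ be the conditional expectation of $N_B$ given the noise in $\Sigma_B$. By Lemma \ref{leak}, $N_B-N_B^*$ has size $C$.

Merge the blocks $B_i$ in consecutive pairs, and repeat until one block remains. For this last block, $N_B^*=N_A$. When $B'$ and $B''$ merge into $B$, the variable $N_B^*-N_{B'}^*-N_{B''}^*$ has size $C$, because $N_B=N_{B'}+N_{B''}$. It depends only on the noise in $\Sigma_B$. The variables created at step $l$ are thus independent, and their sum has size $C\sqrt d/(2^lL)$. With weights $p_l=\kappa2^{-l/4}$, we find that $N_A-\sum_iN_{B_i}^*$ has size $C\sqrt d/L$.

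Finally let $\tilde N_i=N_{B_i}(s_{B_i})$, with independent resamplings. The pairs $(\tilde N_i,N_{B_i}^*)$ are independent, and each $\tilde N_i-N_{B_i}^*$ has size $C$. So $Y_L$ has size $C\sqrt d/L$. The moment bound is Lemma \ref{exp}.
\end{proof}

\subsection{Measurable sets}
\begin{proof}[Proof of Proposition \ref{meas}]
Use the cells of $\R\Sigma$. Let $X_j=N_{A\cap U_j}$, and let $v_j$ be the scaled length of $A\cap U_j$. Then $\sum v_j^{1/2}\le C\sqrt{Vd}$. By H\"older's inequality we may restrict all sums and products to one color.

For $k_j\in\{1,2\}$, the Kac--Rice formula \cite{aw} gives
\begin{equation}\label{kr}
\E\prod_{j\in S}k_j!\binom{X_j}{k_j}=\int_{\prod_S(A\cap U_j)^{k_j}}\Big(\int p_{\underline x}\ \bigotimes_{j\in S}\pi_{\underline x_j}\Big)d\underline x .
\end{equation}
Here $p_{\underline x}$ is the density of $(\ev_{\underline x_j}s)_{j\in S}$. By Newton's interpolation formula, the measures $\pi_{\underline x}$ are
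$$\pi_x=\delta_0(y_1)\,|y_2|\,dy_2,\qquad\pi_{(x,x')}=\delta_0(y_1)\delta_0(y_2)\,|x-x'|\,|y_3|\,|y_3+(x'-x)y_4|\,dy_3\,dy_4 .$$
With \eqref{cov} this gives $\E\prod_SX_j\le\prod_SCv_j$. By Cauchy--Schwarz and Lemma \ref{exp}, for $\theta\ge1$,
\begin{equation}\label{occ}
\E\prod_{j\in S}e^{\theta X_j}\mathbf 1_{X_j\ge1}\le\prod_{j\in S}e^{C\theta^2}v_j^{1/2}.
\end{equation}
Summing over $S$ proves the second bound.

Now let $|\theta|\le1$, $z=e^\theta-1$ and $P_j=1+zX_j+z^2\binom{X_j}2$. We have
$$e^{\theta X_j}\le P_j\,\big(1+\theta^2e^{X_j}\mathbf 1_{X_j\ge1}\big).$$
For $\theta<0$ this is Bonferroni's inequality, and for $\theta\ge0$ it follows from $P_j\ge1+\theta X_j$. By \eqref{occ}, the product of the second factors has mean at most $\exp(C\theta^2\sqrt{Vd})$. By Cauchy--Schwarz, the first bound at $\theta/2$ will therefore follow from
\begin{equation}\label{last}
\E\prod_jP_j\le\exp\sum_j\big(\theta\,\E[X_j]+C\theta^2v_j\big).
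\end{equation}

For $i<j$, extend $K_d$ from $U_i\times U_j$ to a smooth periodic function, and expand it as $\sum k_{pq}\phi_p(x)\phi_q(y)$ in the real trigonometric basis. By (B1) we can arrange that
$$|k_{pq}|\le Ce^{-\kappa\rho(U_i,U_j)}(1+|p|+|q|)^{-20}.$$
With new independent standard Gaussians $\xi_{pq}$ for each pair $i<j$, put
$$\zeta_{ij}=\sum|k_{pq}|^{1/2}\xi_{pq}\phi_p,\qquad\zeta_{ji}=\sum\mathrm{sign}(k_{pq})|k_{pq}|^{1/2}\xi_{pq}\phi_q,\qquad\zeta_i=\sum_{j\ne i}\zeta_{ij}.$$
Then $\E[\zeta_i(x)\zeta_j(y)]=K_d(x,y)$ for $i\ne j$. Also $\E\|\zeta_i\|_{C^3}^4$ is as small as we wish when $R_0$ is large. So $(\ev_{\underline x_j}s)_j$ has the law of $(\ev_{\underline x_j}\zeta_j+Y_j)_j$, where the $Y_j$ are further independent Gaussian vectors. The covariance of $Y_j$ lies between $\kappa$ and $C$, and it depends only on $j$ and $\underline x_j$.

Conditionally on the $\zeta_j$, the density in \eqref{kr} is thus a product. Its $j$-th factor has integral at most $C(1+\|\zeta_j\|_{C^3}^2)$ against $\pi_{\underline x_j}$. Expanding $\prod P_j$ and using \eqref{kr}, we obtain $\E\prod P_j=\E\prod F_j$, where $F_j$ depends only on $\zeta_j$ and
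$$|F_j-1|\le C|\theta|v_j(1+\|\zeta_j\|_{C^3}^2),\qquad\E[F_j]=\E[P_j]=1+\theta\,\E[X_j]+O(\theta^2v_j).$$
Each variable $\xi_{pq}$ occurs in only two of the $F_j$. In this situation Finner's inequality \cite{fin} states that $\E\prod|F_j|\le\prod\E[F_j^2]^{1/2}$. Since $\E[F_j^2]\le1+2\theta\,\E[X_j]+C\theta^2v_j$, this proves \eqref{last}.
\end{proof}

\end{document}
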